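\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ques}[prop]{Question}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\gm}{g_{\mathrm{mod}}}

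\title[Negative Einstein metrics on a homotopy $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$]{Negative Einstein metrics on manifolds homeomorphic to the blown-up projective plane}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract} We construct Einstein metrics of negative scalar curvature on smooth four-manifolds homeomorphic to $\CP\#\CPb$. They are obtained by joining two K\"ahler-Einstein surfaces of Poincar\'e type along their cusps, with opposite orientations and a large twist. Deformations of the divisor obstruct the gluing, and we remove the obstruction by minimising a Hodge norm.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A basic problem in Riemannian geometry, raised in \cite{besse}, is to decide how far the topology of a closed manifold controls the sign of its Einstein metrics. The simplest four-manifolds, $S^4$, $\CP$, $S^2\times S^2$ and $\CP\#\CPb$, all carry Einstein metrics of positive scalar curvature, the last by work of Page \cite{page}. One would like to know whether so little topology also leaves room for the negative sign.

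Catanese and LeBrun \cite{catleb} found a negative Einstein metric on a manifold homeomorphic to $\CP\#8\CPb$, and R\u{a}sdeaconu and \c{S}uvaina \cite{rassuv} did the same for $\CP\#k\CPb$ with $k=5,6,7$. Many new positive Einstein four-manifolds have recently been constructed, see \cite{lisun}, \cite{ozuch}, \cite{brolaf} and \cite{chustern}, and LeBrun and Li \cite{lebli} have given further homeomorphic pairs with opposite signs. The negative metrics in all these pairs are K\"ahler. The non-K\"ahler ones of \cite{anderson06}, \cite{bamler} and \cite{finpre} live on manifolds with infinite fundamental group. As far as we know, $b_2=6$ is the smallest second Betti number of a simply connected negative Einstein four-manifold in the literature. We refer to \cite{andersonsurvey} and \cite{lebrun} for surveys.

\begin{ques}\label{mainques} Is there a closed simply connected four-manifold with $b_2\leq 2$ that carries an Einstein metric of negative scalar curvature?
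\end{ques}

A K\"ahler example would solve Hirzebruch's problem of finding a surface of general type homeomorphic to $S^2\times S^2$ or $\CP\#\CPb$, see \cite{bcp}. In this article we answer Question \ref{mainques} affirmatively, with metrics that are not K\"ahler.

We start from an idea in Sektnan's blow-up theorem for extremal metrics of Poincar\'e type \cite{sektnan}. Along a cusp the linearised equation reduces to an equation on a cylinder over the divisor, and the null space of the corresponding operator on the divisor produces finitely many extra obstructions. One glues modulo these and removes them at the end. In \cite{sektnan} that null space comes from holomorphic vector fields on the divisor. For the Einstein equation it is the tangent space to the Teichm\"uller space of the divisor, and the extra condition becomes a critical point condition there.

\subsection{Statement of results}

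\begin{thm}\label{mainthm} For all large integers $j$ there is a closed smooth four-manifold $M_j$, homeomorphic to $\CP\#\CPb$, with a metric $g_j$ satisfying $\Ric(g_j)=-g_j$. These metrics have holonomy $SO(4)$, and for some $c>0$
$$\Vol(M_j,g_j)=4\pi^2-cj^{-4}+o(j^{-4}).$$
\end{thm}

\begin{rem} We do not determine the diffeomorphism type of $M_j$. Thus either the standard $\CP\#\CPb$ carries infinitely many non-homothetic negative Einstein metrics, or it has an exotic smooth structure which carries one. The ambiguity disappears on taking products, see Corollary \ref{productcor}.
\end{rem}

Theorem \ref{mainthm} comes from a gluing theorem, whose building blocks are the following.

\begin{defn} Let $X$ be a smooth projective surface and $D\subset X$ a smooth connected curve. The pair $(X,D)$ is \textnormal{admissible} if $K_X+D$ is ample, $D^2>0$, $H^2(X,T_X(-\log D))=0$, and the map $H^1(X,T_X(-\log D))\to H^1(D,T_D)$ is injective.
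\end{defn}

For such a pair $D$ has genus at least two. The Kuranishi space of the pair \cite{kawamata} is smooth, with tangent space $H^1(X,T_X(-\log D))$, and its germ embeds in the Teichm\"uller space $\cT$ of $D$.

Let $(X_1,D_1)$ and $(X_2,D_2)$ be admissible, with $D_1^2=D_2^2$, and suppose both curves are identified with one Riemann surface $\Sigma$. Write $m_0\in\cT$ for its modulus and $\cB_1,\cB_2\subset\cT$ for the two Kuranishi spaces. Fix an isomorphism of the two normal circle bundles over $\Sigma$. Given $a\in H^1(\Sigma,2\pi\Z)$, compose this isomorphism with a gauge transformation $\Sigma\to\R/2\pi\Z$ in the class $ja$, and use the result to glue the complements of tubular neighbourhoods of $D_1$ and $D_2$. We call the resulting manifold $M_j$. It is oriented by the complex orientation of $X_1$ and the opposite orientation of $X_2$. Finally, for $m\in\cT$ let $N(m)$ be the mean square of the harmonic representative of $a$, taken with respect to the hyperbolic metric.

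\begin{thm}\label{gluethm} Suppose that $a\neq0$ and that the restriction of $N$ to $\cB_1\cap\cB_2$ has a strict local minimum at $m_0$. Then for all large $j$ there is a metric $g_j$ on $M_j$ with $\Ric(g_j)=-g_j$. Moreover, for some $c>0$,
$$\Vol(M_j,g_j)=2\pi^2\sum_{i=1}^2(K_{X_i}+D_i)^2-cj^{-4}+o(j^{-4}).$$
\end{thm}

For Theorem \ref{mainthm}, $\Sigma$ will be a curve of genus two which is a triple cover of two elliptic curves, in such a way that its Jacobian is their product. The $X_i$ will be ruled surfaces over these elliptic curves. Each half of $M_j$ then kills the fundamental group of the other.

\subsection{Strategy for proving the gluing theorem}

Each $X_i\setminus D_i$ has a complete K\"ahler-Einstein metric, which near infinity is locally close to the product of $\Sigma$ with a hyperbolic cusp. The plan is to
\begin{itemize}
\item replace the two cusps by a hyperbolic cylinder with a waist of length $4\pi\varepsilon$, allowing the moduli $m_i\in\cB_i$ to vary;
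\item solve the Einstein equation modulo a finite dimensional space;
\item maximise the Einstein-Hilbert action over the parameters, and show that the obstruction vanishes at the maximum.
\end{itemize}
Up to positive factors, the variable part of the action has three leading terms,
$$\varepsilon^2D_i^2,\qquad -\varepsilon^3j^2N,\qquad -\varepsilon\,\mathrm{dist}(m_1,m_2)^2.$$
The first two balance when $\varepsilon$ is of order $j^{-2}$, and the third confines the moduli to a neighbourhood of $\cB_1\cap\cB_2$.

The use of a large topological parameter, and the proof of the linear estimate by collapsed limits, go back to Anderson's Dehn filling \cite{anderson06}. The balancing of the waist resembles the stabilisation of wormholes in two-dimensional gravity \cite{malqi}.

\subsection{Organisation of the article}

Section \ref{background} describes the K\"ahler-Einstein metrics near infinity, in families. In Section \ref{kernelsect} we compute the kernel of the linearised operator on these and on the two product models. Section \ref{linearsect} defines the glued metrics and proves a uniform linear estimate. Theorem \ref{gluethm} is proved in Section \ref{nonlinearsect} and Theorem \ref{mainthm} in Section \ref{egsect}.

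\section{Background on K\"ahler-Einstein metrics of Poincar\'e type}\label{background}

\subsection{The Einstein operator}

On a four-manifold put
$$\cE(g)=\Ric(g)+g,\qquad S(g)=\int(\scal_g+2)\,d\mathrm{vol}_g .$$
Let $\delta=-\mathrm{div}$, so that $\Lie_\xi g=2\delta^*\xi$. For a symmetric $2$-tensor $h$ let $\hat h=h-\frac12(\tr h)g$ and $\beta h=\delta\hat h$. Let $L=\nabla^*\nabla-2\mathring R$, where $\mathring Rg=\Ric$. We will use the standard formulae \cite{besse}
\begin{gather}
dS_g(h)=-\langle\cE(g),\hat h\rangle_{L^2},\qquad 2\beta\delta^*=\nabla^*\nabla-\Ric,\label{formulae}\\
d\cE_g(h)=\tfrac12Lh-\delta^*\beta h+\tfrac12\big(\cE(g)\circ h+h\circ\cE(g)\big).\label{linearisation}
\end{gather}
If $\cE(g)=0$, then $S(g)=-2\Vol(g)$.

\subsection{The model cusp and function spaces}

Let $(X,D)$ be admissible and $\Sigma=D$. Choose a smooth family $\gamma_m$ of hyperbolic metrics on $\Sigma$ representing the points $m\in\cT$ near $m_0$. By Moser's argument we may assume that they have a common area form $\omega_\Sigma$, of total area $|\Sigma|$. Let $\pi:Y\to\Sigma$ be the normal circle bundle and
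$$b=2\pi D^2/|\Sigma|>0 .$$

The normal bundle has a Hermitian metric, unique up to scale, whose connection form satisfies $d\vartheta=-b\omega_\Sigma$. Let $\rho$ be the logarithm of the norm. Calabi's ansatz is $\omega_{\mathrm{mod}}=\omega_\Sigma+d(x\vartheta)$, where $x=x(\rho)>0$ is small and
$$\frac{dx}{d\rho}=\varphi(x),\qquad (1-bx)\varphi(x)=x^2-\tfrac23bx^3 .$$
We have
\begin{equation}\label{modelvolume}
\omega_{\mathrm{mod}}^2=2(1-bx)\varphi\,d\rho\wedge\vartheta\wedge\omega_\Sigma,\qquad \frac{d}{d\rho}\log\big((1-bx)\varphi\big)=2x,
\end{equation}
so the Ricci form is $-\omega_{\mathrm{mod}}$. Define $t$ by $dt=-dx/\sqrt\varphi$ and $xe^t\to1$ as $x\to0$. The metric is then
\begin{equation}\label{model}
\begin{gathered}
\gm(\gamma,\vartheta)=dt^2+A_*(t)^2\vartheta^2+B_*(t)^2\gamma,\\
e^tA_*=1+O(e^{-t}),\qquad B_*^2=1-be^{-t}+O(e^{-2t}),
\end{gathered}
\end{equation}
on $[t_*,\infty)\times Y$, where $\gamma$ is the hyperbolic metric of $D$. The functions $A_*$ and $B_*$ depend only on $b$.

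The local covers which unwrap the circle fibres have bounded geometry, and all H\"older norms are computed on unit balls in these covers. We write $C^k_\kappa$ for the space of tensors whose local $C^{k,1/2}$ norms are bounded by a multiple of $e^{\kappa t}$. Unless we say otherwise, a bound $O(\cdot)$ on a tensor is also a bound on each of its covariant derivatives. The volume of the slice $\{t\}\times Y$ is comparable to $e^{-t}$, so $C^0_{1/4}\subset L^2$.

\subsection{Asymptotics in families}

The next lemma uses the splitting of a function into its circle-invariant part and a remainder, as in \cite{auvray} and \cite{sektnan}.

\begin{lem}\label{scalarlem} There is an $\eta\in(0,\frac12)$ with the following property. Let $\Delta=\mathrm{div}\,\mathrm{grad}$ be the Laplacian of a metric $\gm+O(e^{-t})$, and suppose $v\in C^{k+2}_0$ and $(\Delta-2)v\in C^k_{-\kappa}$. If $0<\kappa<1$, then $v\in C^{k+2}_{-\kappa}$. If $1<\kappa\leq1+\eta$, then $v\in\R e^{-t}\oplus C^{k+2}_{-\kappa}$.
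\end{lem}
\begin{proof} By Schauder estimates it is enough to prove pointwise bounds. For $\kappa<1$ the functions $e^{-\kappa t}$ and $e^t$ are strict supersolutions when $t$ is large. Comparing $\pm v$ with $Ce^{-\kappa t}+\varsigma e^t$ and letting $\varsigma\to0$ gives the first claim.

In the second case we now know $v\in C^{k+2}_{-1/2}$, so we may replace the metric by $dt^2+e^{-2t}\vartheta^2+\gamma$. Let $v_0$ be the average of $v$ over the fibres. As these have length $O(e^{-t})$ and $v$ has two bounded derivatives, $|v-v_0|\leq Ce^{-2t}$. Also
$$v_0''-v_0'+\Delta_\gamma v_0-2v_0\in C^k_{-\kappa}.$$
The mean of $v_0$ over $\Sigma$ solves an ODE with characteristic roots $-1$ and $2$, so it is a multiple of $e^{-t}$ up to an error of order $e^{-\kappa t}$. The $L^2(\Sigma)$ norm $n(t)$ of the remaining part satisfies $n''-n'-(2+\lambda_1)n\geq-Ce^{-\kappa t}$ weakly, where $\lambda_1>0$ is the first eigenvalue of $\gamma$. Choose $\eta$ so that $\kappa^2+\kappa<2+\lambda_1$ for $\kappa\leq 1+\eta$. The same comparison gives $n\leq Ce^{-\kappa t}$, and elliptic estimates on the cylinder finish the proof.
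\end{proof}

By \cite{kobayashi} and \cite{tianyau}, if $K_X+D$ is ample then $X\setminus D$ has a unique complete K\"ahler metric with $\Ric=-g$. Near $D$ it is quasi-isometric to the product of a cusp and a disc, with all derivatives bounded in the local covers. Its volume is $2\pi^2(K_X+D)^2$. Finer expansions are given in \cite{schumacher} and \cite{rochonzhang}. We need the following version with parameters.

\begin{prop}\label{asymptprop} Let $(X_m,D_m)$, $m\in\cB$, be the Kuranishi family of an admissible pair. After shrinking $\cB$, one can identify each $X_m\setminus D_m$ with a fixed manifold $X^\circ$ with end $[t_*,\infty)\times Y$, so that the K\"ahler-Einstein metrics satisfy
$$g_m=\gm(\gamma_m,\vartheta_m)+r_m$$
on the end. The connections $\vartheta_m$, the metrics $g_m\in C^k_0$ and the remainders $r_m\in C^k_{-1-\eta}$ depend smoothly on $m$, for every $k$.
\end{prop}
\begin{proof} Choose, smoothly in $m$, conformal maps $(\Sigma,\gamma_m)\to D_m$, lifts of these to the unit normal bundles, and tubular neighbourhoods inducing the identity on the normal bundles. Extend the resulting identifications of the ends over the compact parts. In holomorphic coordinates with $D_m=\{z_1=0\}$, a tubular neighbourhood map changes $(\log z_1,z_2)$ by $O(|z_1|)$, and the same is true after applying $z_1\partial_{z_1}$, $\partial_{z_2}$ and their conjugates. Since $-\log|z_1|\sim e^t$, the complex structure differs from that of the model by a tensor which decays faster than any exponential in $t$. Let $\Omega_m$ be a volume form equal to $\omega_{\mathrm{mod}}^2$ on the end and let $\omega'_m=\ddb\log\Omega_m$. Then $\omega_m'-\omega_{\mathrm{mod}}$ decays in the same way, as do the derivatives of these errors in $m$.

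The K\"ahler-Einstein form is $\omega'_m+\ddb v$, where $v=O(1)$ solves
\begin{equation}\label{MA}
\log\frac{(\omega'_m+\ddb v)^2}{\Omega_m}-v=0 .
\end{equation}
Take $m=m_0$. On the end, \eqref{MA} says that $a^{k\bar l}v_{k\bar l}-v$ is rapidly decaying, for uniformly elliptic coefficients $a^{k\bar l}=O(1)$. The functions $e^{\pm\kappa t}$ are supersolutions for small $\kappa>0$, so $v=O(e^{-\kappa t})$. Then $(\Delta_{\gm}-2)v=O(e^{-2\kappa t})$, and repeated use of Lemma \ref{scalarlem} gives $v\in\R e^{-t}\oplus C^{k+2}_{-1-\eta}$.

Extend $t$ smoothly over $X^\circ$. The left hand side of \eqref{MA} is a smooth map from a neighbourhood of $(m_0,v)$ in $\cB\times(\R e^{-t}\oplus C^{k+2}_{-1-\eta})$ to $C^k_{-1-\eta}$. Its derivative in $v$ is $\frac12\Delta-1$. This is invertible $C^{k+2}_0\to C^k_0$ by the maximum principle, and hence between the present spaces by Lemma \ref{scalarlem}. So $v$ depends smoothly on $m$, and so does its coefficient of $e^{-t}$. By \eqref{modelvolume}, translating $\rho$ by a constant $c$ changes $\log\Omega_m$ by $2ce^{-t}+O(e^{-2t})$. We can therefore rescale the Hermitian metrics, smoothly in $m$, so that this coefficient vanishes. Repeating the argument with these choices proves the proposition.
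\end{proof}

\section{Explicit analysis of the kernel}\label{kernelsect}

\subsection{The K\"ahler-Einstein pieces}

Let $\cK(m)$ be the kernel of $L$ on $C^2_{1/4}(X^\circ)$, for the metric $g_m$. We identify it with the tangent space to $\cB$. This is a non-compact form of a theorem of Koiso \cite{koiso}. Compare also Fujiki's $L^2$ Dolbeault lemma \cite{fujiki}.

\begin{prop}\label{kernelprop} Let $\dot m\in T_m\cB$ and let $\dot g$ be the corresponding derivative of $g_m$. There is a vector field $Z=O(1)$, depending smoothly on $(m,\dot m)$, such that $k(\dot m)=\dot g-\delta^*Z$ satisfies $Lk=0$ and $\beta k=0$. The map $\dot m\mapsto k(\dot m)$ is an isomorphism $T_m\cB\to\cK(m)$, and all elements of $\cK(m)$ are trace-free.
\end{prop}
\begin{proof} By the maximum principle there is a unique bounded solution of $(\nabla^*\nabla+1)Z=2\beta\dot g$. Then $\beta k=0$ by \eqref{formulae}, and $Lk=0$ by \eqref{linearisation}.

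Suppose $\dot m\neq0$. As $\cB$ is embedded in $\cT$, the trace-free and divergence-free part $\sigma$ of $\dot\gamma$ is non-zero. On the end $\dot g=\dot\gamma+O(e^{-t})$. Let $\sigma_R=\chi(t-R)\pi^*\sigma$, for a bump function $\chi\geq0$. Then $\delta\sigma_R=O(e^{-R})$, so $e^R\langle\delta^*Z,\sigma_R\rangle_{L^2}\to0$ as $R\to\infty$. On the other hand $e^R\langle\dot g,\sigma_R\rangle_{L^2}$ has a positive limit. Hence $k(\dot m)\neq0$.

It remains to bound the dimension of $\cK(m)$. We drop $m$ from the notation. On a K\"ahler-Einstein manifold with $\Ric=-g$, the operator $L$ preserves the Hermitian and anti-Hermitian tensors. On the former it is the Hodge Laplacian on $(1,1)$-forms plus $2$. On the latter it is twice the $\bar\partial$-Laplacian on $T^{1,0}$-valued $(0,1)$-forms, see \cite[Ch.~12]{besse}. An element $h\in\cK$ is in $L^2$ with its derivatives, so we may integrate by parts. Thus $h$ is anti-Hermitian, in particular trace-free, and it corresponds to a form $\mu$ with $\bar\partial\mu=0=\bar\partial^*\mu$.

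Near $D=\{z_1=0\}$ use the frame $e_1=z_1\partial_{z_1}$, $e_2=\partial_{z_2}$ of $T_X(-\log D)$, and write
$$\mu=\sum_l\Big(P_l\frac{d\bar z_1}{\bar z_1}+Q_l\,d\bar z_2\Big)\otimes e_l .$$
With $\Lambda=-\log|z_1|$, the bound $|\mu|\leq C\Lambda^{1/4}$ gives
$$|P_1|\leq C\Lambda^{1/4},\qquad |P_2|\leq C\Lambda^{-3/4},\qquad |Q_l|\leq C\Lambda^{5/4}.$$
So $\mu$ is locally integrable on $X$. It is $\bar\partial$-closed across $D$, because the error made by cutting off at $|z_1|=r$ involves only the $Q_l$ and has mass $O(r|\log r|^{5/4})$. This defines a linear map $\cK\to H^1(X,T_X(-\log D))$.

Suppose $\mu=\bar\partial V$ for a distribution $V=\sum V_le_l$, which is necessarily smooth off $D$. The Cauchy transforms in $z_1$ of $P_1/\bar z_1$ and $P_2/\bar z_1$, taken over a fixed disc, are bounded by $C\Lambda^{5/4}$ and $C\Lambda^{1/4}$. They differ from $V_1$ and $V_2$ by distributions which are holomorphic in $z_1$ and bounded near a circle $|z_1|=r$, hence bounded inside it. So $|V|\leq C\Lambda^{1/4}$ and $V\in L^2$. By completeness $\|\mu\|^2=\langle V,\bar\partial^*\mu\rangle=0$. Our map is therefore injective. By upper semicontinuity its target has dimension at most that of $\cB$, which completes the proof.
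\end{proof}

\subsection{The product models}

Consider $\R^2\times\Sigma$ with the metric $ds^2+\ell(s)^2dy^2+\gamma$. We call it the \textit{cusp} if $\ell=e^{-s}$ and the \textit{neck} if $\ell=\cosh s$. On the neck, with $\mathsf e=\ell\,dy$, put
\begin{equation}\label{qdefn}
q_1=\sech^2s\,(ds^2-\mathsf e^2),\qquad q_2=\sech^2s\,(ds\otimes\mathsf e+\mathsf e\otimes ds).
\end{equation}
These are the real and imaginary parts of a holomorphic quadratic differential on the first factor, so $\beta q_i=0$ and $Lq_i=0$.

\begin{lem}\label{modellem} Let $h$ be invariant under translation in $y$, with $Lh=0$. On the cusp, $|h|\leq Ce^{s/4}$ implies $h=0$. On the neck, $|h|\leq Ce^{-|s|/4}$ implies that $h$ is a linear combination of $q_1$ and $q_2$.
\end{lem}
\begin{proof} On a product of hyperbolic surfaces, $L$ is $\nabla^*\nabla+2$ on the two trace parts, $\nabla^*\nabla$ on the mixed part and $\nabla^*\nabla-2$ on the two trace-free parts. Use the coframe $ds,\mathsf e$, and expand in eigensections of $\nabla^*\nabla$ on $\Sigma$. Each coefficient satisfies
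$$-u''-Hu'+Vu=0,\qquad H=\ell'/\ell .$$
On the trace-free tensors of $\R^2$ we have $V=4H^2-2+\lambda$, where $\lambda\geq0$ is an eigenvalue on functions. In all other cases $V\geq0$, since $\nabla^*\nabla\geq2$ on trace-free symmetric tensors on $\Sigma$.

On the cusp $H=-1$ and $V$ is always a non-negative constant. No characteristic root then lies in $(0,1)$, so $u=0$. On the neck the maximum principle deals with $V\geq0$. In the remaining case $V\to2+\lambda$ exponentially, so a decaying solution is $O(e^{-2|s|})$. Writing $u=v\sech^2s$, we get $(\sech^3s\,v')'=\lambda\sech^3s\,v$ with $v$ and $v'$ bounded. Multiplying by $v$ and integrating shows that $v$ is constant and $\lambda v=0$.
\end{proof}

\section{Linear theory on the glued manifolds}\label{linearsect}

From now on we assume the hypotheses of Theorem \ref{gluethm}. We take $\cB_1,\cB_2$ to be closed balls about $m_0$, so small that the results above apply and that $m_0$ is the only minimum of $N$ on $\cB_1\cap\cB_2$. Fix coordinates on $\cT$ near $m_0$ and put
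$$\nu_0=\frac{2\pi b}{3N(m_0)}.$$
Our parameters are $p=(m_1,m_2,T,\theta)\in\cB_1\times\cB_2\times\R\times\R/2\pi\Z$. We write $\varepsilon=e^{-T}$ and $\nu=\varepsilon j^2$, and let $\mathcal P_j$ be the compact set on which
$$|m_1-m_2|\leq j^{-1},\qquad \nu_0/2\leq\nu\leq2\nu_0 .$$
All estimates below are uniform on $\mathcal P_j$ as $j\to\infty$.

\subsection{The approximate solutions}

The derivative of $\gamma_m$ at $m_1$ in the direction $m_2-m_1$ is trace-free. It therefore splits uniquely as $\sigma+\Lie_V\gamma_{m_1}$, with $\sigma$ trace-free and divergence-free and $V$ area-preserving. The norm of $\sigma$ is comparable to $|m_1-m_2|$. For $\lambda\in[0,1]$ let
$$\gamma^\lambda=\exp(-\lambda V)^*\gamma_{m_1+\lambda(m_2-m_1)}.$$
These are hyperbolic metrics with area form $\omega_\Sigma$.

Let $\vartheta_i$ and $r_i$ be the connection and the remainder of $g_{m_i}$ on $X_i^\circ$. Let $\psi:Y\to Y$ be the time one flow of the $\vartheta_1$-horizontal lift of $-V$. Let $u:\Sigma\to\R/2\pi\Z$ vanish at a fixed base point, with $du$ the $\gamma_{m_1}$-harmonic representative of $a$. We realise $M_j$ by gluing the regions $\{t\leq T\}$ of $X_1^\circ$ and $X_2^\circ$ with the map
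$$\Psi(y)=e^{i(ju(\pi y)+\theta)}\cdot\psi(y).$$
Then $\Psi^*\gamma_{m_2}=\gamma^1$ and $\Psi^*\vartheta_2=\vartheta_1+\alpha$, for a closed $1$-form $\alpha$ on $\Sigma$. For every $\lambda$,
\begin{equation}\label{data}
\begin{gathered}
\alpha=j\,du+O(1),\qquad \partial_\lambda\gamma^\lambda=\sigma+O(\varepsilon),\qquad \partial^2_\lambda\gamma^\lambda=O(\varepsilon),\\
\delta_{\gamma^\lambda}\alpha=O(1),\qquad \delta_{\gamma^\lambda}\partial_\lambda\gamma^\lambda=O(\varepsilon).
\end{gathered}
\end{equation}

Put $s=t-T$ on the first end and $s=T-t$ on the second. Using $\Psi$, the union of the ends is the product of an interval with $Y$, and $e^{-t}=\varepsilon e^{|s|}$. Take cut-off functions of fixed shape, with $\chi_0=0$ for $t\leq T/4$ and $\chi_0=1$ for $t\geq T/4+1$, and with $\chi_1=0$ for $|s|\leq2$ and $\chi_1=1$ for $|s|\geq3$. For $s\leq0$ define
$$f(s)=\frac{2\chi_0}{\pi}\int_{-\infty}^s\sech^3,\qquad \lambda(s)=\frac{\chi_0}{\pi}\int_{-\infty}^s\sech ,$$
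and extend these smoothly by $f(s)=1-f(-s)$ and $\lambda(s)=1-\lambda(-s)$. Set
\begin{gather*}
A=e^{-t}\big(1+\chi_0e^{-2|s|}\big)\big(1+\chi_1(e^tA_*-1)\big),\qquad B^2=1-\chi_1(1-B_*^2),\\
\bar g=ds^2+A^2(\vartheta_1+f\alpha)^2+B^2\gamma^{\lambda(s)} .
\end{gather*}
For $|s|\leq2$ we have $A=2\varepsilon\cosh s$ and $B=1$. The approximate solution $g_p$ is $\bar g+\chi_1r_i$ on the $i$th end. It equals $g_{m_i}$ where $t\leq T/4$, and we extend it by $g_{m_i}$ over the rest of $M_j$. On either end
\begin{equation}\label{Pbound}
\bar g-\gm=O\big(e^{-2|s|}+\varepsilon^{1/2}e^{-|s|}\big)\qquad\text{for }|s|\geq3 .
\end{equation}

\subsection{The uniform estimate}

Let $\|\cdot\|_k$ be the supremum over $M_j$ of the local $C^{k,1/2}$ norm divided by the weight $e^{(t-T)/4}$. The weight is at most $1$ and at least a constant times $\varepsilon^{1/4}$.

Fix a compactly supported $\chi\geq0$ on each $X_i^\circ$ such that $\int\chi|k|^2$ is positive definite on $\cK_i(m)$ for all $m\in\cB_i$, and let $W_i=\chi\cK_i(m_i)$. Let $W_0$ be the span of $q_1$ and $q_2$ multiplied by a fixed non-negative bump function of $s$ supported in $[-1,1]$. Here \eqref{qdefn} is read with $\mathsf e=A(\vartheta_1+f\alpha)$. The obstruction space
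$$W=W_0\oplus W_1\oplus W_2$$
consists of trace-free tensors and has the same dimension as $\mathcal P_j$.

\begin{prop}\label{linearprop} For large $j$ the map $(h,w)\mapsto Lh-w$, defined for $w\in W$ and for $h\in C^{2,1/2}$ which are $L^2$-orthogonal to $W$, is an isomorphism onto $C^{0,1/2}$. Moreover,
$$\|h\|_2+\|w\|_0\leq C\|Lh-w\|_0 .$$
\end{prop}
\begin{proof} The map has index zero, so only the estimate needs proof. If it fails, there is a sequence with $j\to\infty$, $\|h\|_2+\|w\|_0=1$ and $\|Lh-w\|_0\to0$. We pass to subsequences freely, and assume that $m_1,m_2\to m$.

On compact subsets of $X_i^\circ$, the pair $\varepsilon^{-1/4}(h,w)$ converges to $(h_\infty,w_\infty)$, with $h_\infty\in C^2_{1/4}$ orthogonal to $\chi\cK_i(m)$ and $Lh_\infty=w_\infty\in\chi\cK_i(m)$. Pairing with $\cK_i(m)$ gives $w_\infty=0$. Then $h_\infty\in\cK_i(m)$, so $h_\infty=0$.

Next consider base points with $t\to\infty$. Over a disc in $\Sigma$, unwrap the fibres and rescale the fibre coordinate to have length comparable to one at the base point. We use the trivialisation from the end containing that point. The metrics converge smoothly on compact sets, to the neck if $s$ stays bounded and to the cusp otherwise. Lifted tensors are periodic in $y$ with period tending to zero, so their limits are invariant in $y$. The transition maps between discs tend to the identity in $y$, so the limits are defined on all of $\R^2\times\Sigma$.

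On the neck we get $Lh_\infty=w_\infty\in W_0$, where $|h_\infty|\leq Ce^{-|s|/4}$ and $h_\infty$ is orthogonal to $W_0$ for the measure $\cosh s\,ds\,\omega_\Sigma$. Since $q_i=O(e^{-2|s|})$, we can pair with $q_i$ and integrate by parts, which gives $w_\infty=0$. Lemma \ref{modellem} and the orthogonality then give $h_\infty=0$.

It follows that $\|w\|_0\to0$. By the Schauder estimates there are points at which $|h|e^{(T-t)/4}$ is bounded below. By the above, both $t$ and $|s|$ tend to infinity along them. Dividing by the weight at these points, we obtain a non-zero solution on the cusp which is bounded by $Ce^{s/4}$. This contradicts Lemma \ref{modellem}.
\end{proof}

\section{Solving the non-linear equation}\label{nonlinearsect}

\subsection{The error and the action of the approximate solutions}

\begin{lem}\label{errorlem} We have $\|\cE(g_p)\|_0\leq C\varepsilon$.
\end{lem}
\begin{proof} Write $\bar g=ds^2+G_s$ and $K=\frac12G_s^{-1}G_s'$. The normal, mixed and tangential parts of $\Ric(\bar g)$ are
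$$-\tr K'-\tr K^2,\qquad \mathrm{div}K-d\tr K,\qquad \Ric(G_s)-K'-(\tr K)K .$$
In an orthonormal frame, $K$ is the sum of $\mathrm{diag}(A'/A,B'/B,B'/B)$, an off-diagonal term $\frac{A}{2B}f'\alpha$, and a trace-free horizontal term $\frac12\lambda'\partial_\lambda\gamma^\lambda$. We call the last two the small terms. They are $O(\varepsilon^{1/2}e^{-|s|})$. As $\gamma^\lambda$ is hyperbolic and $\alpha$ is closed, $\Ric(G_s)$ is diagonal and depends only on $A$, $B$ and $b$. So $\Ric(\bar g)$ is the diagonal tensor with entries
\begin{equation}\label{diagonal}
\begin{gathered}
-\frac{A''}{A}-\frac{2B''}{B},\qquad -\frac{A''}{A}-\frac{2A'B'}{AB}+\frac{b^2A^2}{2B^4},\\
-\frac{1+B'^2}{B^2}-\frac{B''}{B}-\frac{A'B'}{AB}-\frac{b^2A^2}{2B^4}\quad(\text{twice}),
\end{gathered}
\end{equation}
plus terms of three kinds:
\begin{enumerate}
\item constant multiples of $\dfrac{(A^3f')'}{A^2B}\alpha$ and $\dfrac{(AB^2\lambda')'}{AB^2}\partial_\lambda\gamma^\lambda$;
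\item products of two small terms, and terms containing $Af'\delta\alpha$, $\lambda'\delta\partial_\lambda\gamma^\lambda$ or $\lambda'^2\partial_\lambda^2\gamma^\lambda$, all of which are $O(\varepsilon e^{-|s|})$ by \eqref{data};
\item products of a small term with $bA/B^2$, which are $O(\varepsilon^{3/2})$.
\end{enumerate}

Where $\chi_0=1$ we have $A=2\varepsilon\cosh s\,(1+O(e^{-t}))$ and $B=1+O(e^{-t})$, while $f'\cosh^3s$ and $\lambda'\cosh s$ are constant. So the terms (1) are $O(\varepsilon^{3/2})$ there. For $|s|\leq3$ the entries \eqref{diagonal} are $-1+O(\varepsilon)$. For $|s|\geq3$ and $\chi_0=1$ we compare them with the entries for $(A_*,B_*)$, which equal $-1$. The only change is that the factor $e^{-t}$ in $A_*$ has become $2\varepsilon\cosh s$. Both factors equal their second derivatives, and their logarithmic derivatives differ by $O(e^{-2|s|})$. In \eqref{diagonal} this difference is always multiplied by $O(e^{-t})$. Hence the entries are $-1+O(\varepsilon e^{-|s|})$, and
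$$\cE(\bar g)=O\big(\varepsilon e^{-|s|}+\varepsilon^{3/2}\big)\qquad\text{where }\chi_0=1 .$$
This is at most $C\varepsilon$ times the weight. Where $\chi_0$ varies, \eqref{Pbound} gives $\cE(\bar g)=O(\varepsilon^{5/4})$, and the weight is comparable to $\varepsilon^{3/16}$.

Finally, both $\gm$ and $\gm+r_i$ are Einstein. So for $|s|\geq3$ the difference $\cE(g_p)-\cE(\bar g)$ is bounded by the product of $e^{-(1+\eta)t}$ with \eqref{Pbound}, which is again $O(\varepsilon e^{-|s|}+\varepsilon^{3/2})$. For $|s|\leq3$ it is $O(\varepsilon^{1+\eta})$.
\end{proof}

Let $S_\infty=S(g_{m_1})+S(g_{m_2})=-4\pi^2\sum_i(K_{X_i}+D_i)^2$, which does not depend on $p$. We write $[\,\cdot\,]_\Sigma$ for the mean over $\Sigma$.

\begin{lem}\label{actionlem} We have
$$S(g_p)=S_\infty+4\pi|\Sigma|\Big(4b\varepsilon^2-\frac4\pi\varepsilon^3j^2N(m_1)-\frac{\varepsilon}{4\pi}\big[|\sigma|^2\big]_\Sigma\Big)+o(\varepsilon^2).$$
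\end{lem}
\begin{proof} We treat the first end, as the second gives the same contribution. We must compare the action of $g_p$ on $T/4\leq t\leq T$ with that of $g_{m_1}$ on $t\geq T/4$.

First we show that dropping $r_1$ from both metrics changes the difference by $O(\varepsilon^{2+\eta})$. This is clear on $t\geq T-3$. On $T/4\leq t\leq T-3$ we are adding the same tensor $P=\bar g-\gm$ to the two Einstein metrics $\gm+r_1$ and $\gm$. In each case the term of the action which is linear in $P$ is a boundary term at $t=T-3$, and the two boundary terms differ by $O(\varepsilon^{2+\eta})$. By \eqref{Pbound}, the higher order terms differ by at most
$$C\int_{T/4}^Te^{-(1+\eta)t}\big(e^{-4|s|}+\varepsilon e^{-2|s|}\big)e^{-t}\,dt=O(\varepsilon^{2+\eta}).$$

Now put $U=1-B^2$. We have $\scal(\bar g)=\scal(G_s)-2\tr K'-(\tr K)^2-\tr K^2$ and $\scal(G_s)=-2B^{-2}-\frac12b^2A^2B^{-4}$. So the action of $\bar g$ is $2\pi|\Sigma|$ times the integral in $s$ of
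\begin{multline*}
-2(B^2A')'+\Big\{2A(U''-U)+2AB'^2-\frac{b^2A^3}{2B^2}\Big\}\\
-\frac12A^3f'^2\big[|\alpha|^2\big]_\Sigma-\frac14AB^2\lambda'^2\big[|\partial_\lambda\gamma^\lambda|^2\big]_\Sigma .
\end{multline*}
The same formula with $A_*,B_*$, and without the last two terms, applies to $\gm$. The first term contributes equally in the two cases, since $A'=0$ at $s=0$ and $A_*'\to0$ at infinity.

For the model each of the three terms in braces is $O(e^{-3t})$, by \eqref{model}. On $T/4\leq t\leq T-3$, passing to $\bar g$ multiplies each of them by $1+O(\varepsilon^2e^{2t})$, so the integrals differ by $O(\varepsilon^{9/4})$. On $t\geq T-3$ everything in braces contributes $O(\varepsilon^3)$, except for the term $2A(U''-U)$ of $\bar g$. There $A=2\varepsilon\cosh s+O(\varepsilon^2)$, while $U=b\varepsilon e^{-s}+O(\varepsilon^2)$ at $s=-3$ and $U=0$ near $s=0$. Thus
$$\int_{-3}^02A(U''-U)\,ds=2\big(AU'-A'U\big)\Big|_{-3}^0+O(\varepsilon^3)=4b\varepsilon^2+O(\varepsilon^3).$$
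Finally, $\int_{-\infty}^0\sech^3=\pi/4$ and $\int_{-\infty}^0\sech=\pi/2$. By \eqref{data}, the last two terms therefore contribute $-\frac4\pi\varepsilon^3j^2N(m_1)$ and $-\frac{\varepsilon}{4\pi}[|\sigma|^2]_\Sigma$, up to $o(\varepsilon^2)$.
\end{proof}

\subsection{Solving modulo the obstructions}

We fix the gauge in a way that keeps the problem variational. With all operators and inner products taken with respect to $g_p$, let
$$S_p(h)=S(g_p+h)-\tfrac12\|\beta h\|_{L^2}^2 .$$
By \eqref{formulae}, its derivative at $h$ is $k\mapsto-\langle\Phi(h),\hat k\rangle_{L^2}$, where
$$\Phi(h)=\mathcal A(h)\cE(g_p+h)+\delta^*\beta h .$$
Here $\mathcal A(h)$ is an endomorphism depending smoothly on the pointwise value of $h$, and $\mathcal A(0)$ is the identity. Write $\Phi(h)=\cE(g_p)+\frac12Lh+Q(h)$. By \eqref{linearisation}, Lemma \ref{errorlem} and the fact that the weight is at most $1$,
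$$\|Q(h)-Q(h')\|_0\leq C\big(\varepsilon+\|h\|_2+\|h'\|_2\big)\|h-h'\|_2$$
for small $h$ and $h'$. Proposition \ref{linearprop} and the Contraction Mapping Theorem now give a solution of
\begin{equation}\label{reduced}
\Phi(h_p)=w_p\in W,\qquad h_p\perp W,\qquad \|h_p\|_2\leq C\varepsilon ,
\end{equation}
which is unique in a ball of fixed radius. It is smooth by elliptic regularity, and it depends smoothly on $p$ by the Implicit Function Theorem.

Define $F:\mathcal P_j\to\R$ by $F(p)=S_p(h_p)$. The square of the weight has integral $O(\varepsilon^{1/2})$ over $M_j$, so Lemma \ref{errorlem} and \eqref{reduced} give
\begin{equation}\label{Fexpansion}
F(p)=S(g_p)+O(\varepsilon^{5/2}).
\end{equation}

\subsection{Removing the obstructions}

\begin{prop}\label{criticalprop} Let $j$ be large and let $p$ be an interior critical point of $F$. Then $\beta h_p=0$ and $\cE(g_p+h_p)=0$.
\end{prop}
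\begin{proof} Write $h=h_p$, $w=w_p$, $g=g_p+h$ and $\xi=\beta h$. In this proof $\|\cdot\|$ is the $L^2$ norm. As $w$ is trace-free, \eqref{reduced} says that
\begin{equation}\label{gradient}
dS_g(k)=-\langle w,k\rangle+\langle\xi,\beta k\rangle\qquad\text{for all }k .
\end{equation}
This vanishes for $k=\Lie_\xi g=2\delta^*\xi+\Lie_\xi h$. We have $\|\Lie_\xi h\|\leq C\varepsilon\|\xi\|_{H^1}$, and $\langle\xi,2\beta\delta^*\xi\rangle\geq\frac12\|\xi\|^2_{H^1}$ by \eqref{formulae}. Hence
\begin{equation}\label{bianchi}
\|\xi\|_{H^1}\leq C\|w\|,\qquad |dS_g(k)|\leq C\|w\|\,\|k\| .
\end{equation}
It is therefore enough to show that $w=0$.

To differentiate in $p$ we have to identify nearby glued manifolds, and $F$ does not depend on how this is done. We will exhibit $\dim W$ variations of $p$ for which the variation of $g_p$ has the form $\dot g=k+\delta^*Z$, where
\begin{equation}\label{variations}
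\|\dot g\|_{H^1}+\|Z\|_{H^1}\leq C,\qquad \|\beta k\|=o(1),\qquad \|w\|\leq C\max_k|\langle w,k\rangle| .
\end{equation}

\textit{The moduli.} Vary $m_i$ along a vector $\dot m$ of a fixed frame, and absorb the change of $\Psi$ by an isotopy supported in $|s|\leq1$. The derivative of $\Psi$ is a circle-invariant vector field, with bounded horizontal part and with vertical part of length $O(j\varepsilon)$. So $\dot g=O(1)$. Let $Z$ be the field of Proposition \ref{kernelprop}, cut off near $t=T/4$. Then $k=O(1)$. Outside a set of volume $o(1)$, it equals $k(\dot m)$ on the $i$th piece and $0$ on the other. This gives the first two bounds in \eqref{variations}. By Proposition \ref{kernelprop}, the pairing of these tensors with $W_i$ is uniformly non-degenerate. Their pairing with a unit vector in either of the other two summands of $W$ is $o(1)$.

\textit{The length.} Let $\zeta=\chi_0\tanh s+(1-\chi_0)\,\mathrm{sign}(s)$. When $T$ changes by $T'$, use the identification $s\mapsto s+T'\zeta(s)$, which is the identity on both pieces where $t\leq T/4$. The derivative of $g_p$ vanishes there and is $O(e^{-|s|})$ elsewhere. In the neck limit it converges to $-2\mathsf e^2+\Lie_{\tanh s\,\partial_s}(ds^2+\mathsf e^2)=2q_1$.

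\textit{The angle.} When $\theta$ changes by $\theta'$, rotate the fibres by $-\theta'f(s)$. This is again the identity on both pieces where $t\leq T/4$. The derivative of $g_p$ along $\varepsilon^{-1}\partial_\theta$ is $O(e^{-|s|})$, and in the neck limit it converges to $-\frac4\pi q_2$.

In the last two cases we multiply the variation by $\varepsilon^{-1/2}$ and take $Z=0$. The slices have volume comparable to $\varepsilon e^{|s|}$ and $\beta q_i=0$, so dominated convergence gives the first two bounds in \eqref{variations}. These two tensors are orthogonal to $W_1\oplus W_2$, and their pairing with $W_0$ is uniformly non-degenerate. This proves \eqref{variations}.

Now differentiate $F$ along one of these variations. There are three contributions. The first is $dS_g(\dot g)$. The second comes from the dependence of $\frac12\|\beta h\|^2$ on $g_p$, and is at most $C\varepsilon\|\xi\|\,\|\dot g\|_{H^1}$. The third is $-\langle w,\dot h\rangle$. To estimate it, extend $w$ to nearby $p$ with constant coefficients in the natural basis of $W$. Then $\|\dot w\|_{L^1}\leq C\|w\|$. For the length and the angle this holds because $\dot w$ is bounded by $C\varepsilon^{-1}\|w\|$ and is supported in a set of volume $O(\varepsilon)$. Differentiating $\langle w,h\rangle=0$ now gives $|\langle w,\dot h\rangle|\leq C\varepsilon\|w\|$. So
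$$0=\dot F=dS_g(\dot g)+O(\varepsilon\|w\|).$$
By diffeomorphism invariance and \eqref{bianchi}, $dS_g(\delta^*Z)=-\frac12dS_g(\Lie_Zh)=O(\varepsilon\|w\|)$. Equations \eqref{gradient}, \eqref{bianchi} and \eqref{variations} then give $\langle w,k\rangle=o(1)\|w\|$ for each $k$. The last bound in \eqref{variations} forces $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluethm}] Let $G(m,\nu)=4b\nu^2-\frac4\pi\nu^3N(m)$. By Lemma \ref{actionlem} and \eqref{Fexpansion},
$$\frac{j^4}{4\pi|\Sigma|}\big(F(p)-S_\infty\big)=G(m_1,\nu)-\frac{\nu}{4\pi}\big[|j\sigma|^2\big]_\Sigma+o(1).$$
On $(\cB_1\cap\cB_2)\times[\nu_0/2,2\nu_0]$ the function $G$ attains its maximum only at $(m_0,\nu_0)$, where it equals $\frac43b\nu_0^2$.

Let $p_j$ maximise $F$ on $\mathcal P_j$. Along any convergent subsequence, $m_1$ and $m_2$ have a common limit in $\cB_1\cap\cB_2$. Comparing with a point at which $m_1=m_2=m_0$ and $\nu=\nu_0$, we see that $m_i\to m_0$, $\nu\to\nu_0$ and $j\sigma\to0$. In particular $j|m_1-m_2|\to0$. So $p_j$ is an interior point for large $j$, and $g_j=g_{p_j}+h_{p_j}$ is Einstein by Proposition \ref{criticalprop}. Since $F(p_j)=-2\Vol(g_j)$, the volume formula holds with $c=\frac{8\pi}{3}|\Sigma|b\nu_0^2$.
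\end{proof}

\section{The example}\label{egsect}

We now find data for Theorem \ref{gluethm} for which $M_j$ is simply connected with $b_2=2$.

\subsection{Triple covers of elliptic curves}

\begin{lem}\label{triplelem} Let $\Sigma\to E$ be a map of degree three from a smooth curve of genus two to an elliptic curve. Then it factors through an embedding of $\Sigma$ as a divisor $D$ in a $\mathbb P^1$-bundle $X\to E$. The pair $(X,D)$ is admissible, $D$ is ample, $D^2=3$ and $(K_X+D)^2=1$.
\end{lem}
\begin{proof} Write the direct image of $\mathcal O_\Sigma$ as $\mathcal O_E\oplus\mathcal V^*$. The bundle $\mathcal V$ has rank two, and degree one by Riemann-Roch. By the structure theorem for Gorenstein triple covers \cite{caseke}, $\Sigma$ embeds in the bundle $X=\mathbb P(\mathcal V)$ of rank one quotients, as the zero set of a section of $\mathcal O(3)\otimes(\det\mathcal V)^{-1}$. Let $\mathsf h$ be the class of $\mathcal O(1)$ and $\mathsf f$ that of a fibre. Then
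\begin{equation}\label{classes}
\mathsf h^2=\mathsf h\cdot\mathsf f=1,\quad \mathsf f^2=0,\qquad D\equiv3\mathsf h-\mathsf f,\qquad K_X+D\equiv\mathsf h .
\end{equation}
If $\mathcal V$ were decomposable, there would be a section $C$ with $\mathsf h\cdot C\leq0$, and so $D\cdot C<0$. This is impossible as $D$ is irreducible and is not a section. So $X$ is the ruled surface with invariant $e=-1$, on which $k\mathsf h+l\mathsf f$ is ample exactly when $k>0$ and $2l>-k$ \cite[V.2.21]{hartshorne}. Hence $D$ and $K_X+D$ are ample.

The bundle $T_X$ is an extension of $\mathcal O_X$ by $K_X^{-1}$. It follows that $H^2(T_X)=0$, and by Kodaira vanishing that $H^1(T_X(-D))=0$. The normal bundle of $D$ has degree $3$, so $H^1(\mathcal O_D(D))=0$. The exact sequences
\begin{gather*}
0\to T_X(-\log D)\to T_X\to\mathcal O_D(D)\to0,\\
0\to T_X(-D)\to T_X(-\log D)\to T_D\to0
\end{gather*}
now give the two cohomological conditions.
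\end{proof}

\subsection{A curve with two triple covers}

Curves of genus two on products of elliptic curves were studied by Hayashida-Nishi \cite{haynis} and Kani \cite{kani}. We need one such family, and we check its properties directly. For $\tau$ in the upper half-plane let
$$E_1=\C/(\Z+\tau\Z),\qquad E_2=\C/(\Z+8\tau\Z),\qquad J_\tau=E_1\times E_2 .$$
The Hermitian form on $\C^2$ with matrix
\begin{equation}\label{polarisation}
\frac{1}{\operatorname{Im}\tau}\begin{pmatrix}3&1\\1&3/8\end{pmatrix}
\end{equation}
is positive, and its imaginary part is integral on the lattice. Its determinant is the reciprocal of the covolume $8(\operatorname{Im}\tau)^2$. So it defines a principal polarisation $\Theta$, which has degree $3$ on both factors.

By a theorem of Weil, a principal polarisation of an abelian surface is given by a smooth curve of genus two, with that surface as its Jacobian, unless it has degree one on some elliptic curve. Suppose $\tau$ is not quadratic over $\mathbb Q$. The elliptic subgroups of $J_\tau$ are then the images of the lines $\C\cdot(k,l)$, with $k,l$ coprime integers. Put $d=\gcd(l,8)$. The lattice of this line is $\Z+(8/d)\tau\Z$, so the degree of $\Theta$ on it is
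$$(24k^2+16kl+3l^2)/d .$$
This is even if $d$ is $2$ or $4$, and is congruent to $3$ modulo $8$ if $d$ is $1$ or $8$. Thus $\Theta$ is smooth for $\tau$ in a non-empty open set $\mathcal U$.

Write points of $\C^2$ as $\mathbf x+\tau\mathbf y$ with $\mathbf x,\mathbf y\in\R^2$. This identifies all the $J_\tau$ with one polarised real torus. For linearly independent $\mathbf v,\mathbf v'\in\mathbb Q^2$, consider the class $\mathbf v\cdot d\mathbf x+\mathbf v'\cdot d\mathbf y$. Its squared Hodge norm is computed with the form dual to \eqref{polarisation}. Up to a fixed positive factor it is
\begin{equation}\label{hodgenorm}
\frac{I(\tau\mathbf v-\mathbf v',\bar\tau\mathbf v-\mathbf v')}{\operatorname{Im}\tau}=I(\mathbf v,\mathbf v)\Big(\frac{|\tau-\tau_0|^2}{\operatorname{Im}\tau}+2\operatorname{Im}\tau_0\Big).
\end{equation}
Here $I$ is the bilinear form with matrix $\left(\begin{smallmatrix}3&-8\\-8&24\end{smallmatrix}\right)$, and $\tau_0$ is the root of $I(\tau\mathbf v-\mathbf v',\tau\mathbf v-\mathbf v')=0$ in the upper half-plane. Replacing $\mathbf v'$ by $r\mathbf v'+r'\mathbf v$, with $r>0$ and $r'$ rational, replaces $\tau_0$ by $r\tau_0+r'$. So we may assume that $\tau_0\in\mathcal U$.

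Let $\Sigma\subset J_{\tau_0}$ be the theta curve, and let $a$ be a non-zero multiple of the above class which lies in $H^1(\Sigma,2\pi\Z)$. The two projections $\Sigma\to E_i$ have degree three, and they induce an isomorphism
\begin{equation}\label{homologyiso}
H_1(\Sigma,\Z)\cong H_1(E_1,\Z)\oplus H_1(E_2,\Z).
\end{equation}
Let $(X_i,D_i)$ be the corresponding pairs from Lemma \ref{triplelem}.

\begin{lem}\label{minimumlem} The restriction of $N$ to $\cB_1\cap\cB_2$ has a strict local minimum at $m_0$.
\end{lem}
\begin{proof} Let $m\in\cB_1\cap\cB_2$ be close to $m_0$. The restriction maps $H^1(X_{i,m})\to H^1(\Sigma_m)$ are morphisms of Hodge structures. So the complex structure of the Jacobian of $\Sigma_m$ preserves both summands of \eqref{homologyiso}, tensored with $\R$. It also preserves the intersection form. By \eqref{polarisation}, the mixed part of this form is the area form of $E_1$ with the natural covering $E_2\to E_1$ applied to one argument. This covering is therefore still holomorphic. Hence the marked Jacobian of $\Sigma_m$ is $J_\tau$ for some $\tau$. The period map is locally injective in genus two, so $\tau\neq\tau_0$ if $m\neq m_0$. The claim follows from \eqref{hodgenorm}.
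\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

By Lemmas \ref{triplelem} and \ref{minimumlem}, Theorem \ref{gluethm} applies. It gives Einstein metrics $g_j$ on $M_j$ with the stated volumes. It remains to find the topology and the holonomy.

As $D_i$ is ample, $X_i^\circ$ is obtained from its end by attaching handles of index at least two. So $\pi_1(Y)\to\pi_1(X_i^\circ)$ is onto, and $\pi_1(M_j)$ is a quotient of $\pi_1(Y)$. Let $\mathsf c$ be the class of the circle fibre, which is central. The gluing map covers a map of $\Sigma$ isotopic to the identity. Therefore $\pi_1(M_j)/\langle\mathsf c\rangle$ is the pushout of
$$\pi_1(E_1)\longleftarrow\pi_1(\Sigma)\longrightarrow\pi_1(E_2).$$
By \eqref{homologyiso}, the kernel of each arrow maps onto the target of the other, so the pushout is trivial. Thus $\pi_1(M_j)$ is cyclic, generated by $\mathsf c$. But $D_1\cdot\mathsf h=2$ and $D_1\cdot\mathsf f=3$ by \eqref{classes}, so $\mathsf c$ is null-homologous in $X_1^\circ$. Hence $M_j$ is simply connected.

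Each $X_i$ has Euler characteristic and signature zero. So each $X_i^\circ$ has Euler characteristic $2$ and signature $-1$. The two pieces have opposite orientations in $M_j$, which therefore has Euler characteristic $4$ and signature $0$. The class $3\mathsf h-2\mathsf f$ is orthogonal to $D_1$, so it comes from $H_2(X_1^\circ,\Z)$, and its square is $-3$. The intersection form of $M_j$ is thus odd and indefinite of rank two. By Freedman's classification \cite{freedman}, $M_j$ is homeomorphic to $\CP\#\CPb$.

A closed simply connected four-manifold with $\Ric=-g$ is neither a Riemannian product nor a symmetric space. By Berger's classification it is either K\"ahler or has holonomy $SO(4)$. A K\"ahler metric on $M_j$ with $\Ric=-g$, for either orientation, would have volume $2\pi^2c_1^2=16\pi^2$. Our metrics have volume less than $4\pi^2$, and this completes the proof. \qed

\medskip

The argument of Catanese and LeBrun \cite{catleb} now gives a statement about a standard smooth structure.

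\begin{cor}\label{productcor} The standard smooth manifold $(\CP\#\CPb)\times(\CP\#\CPb)$ carries infinitely many non-homothetic Einstein metrics of negative scalar curvature, as well as one of positive scalar curvature.
\end{cor}
\begin{proof} Closed simply connected smooth four-manifolds with isomorphic intersection forms are $h$-cobordant \cite{wall}. So $M_j\times M_j$ is $h$-cobordant to the manifold in the statement, and hence diffeomorphic to it by Smale's $h$-cobordism theorem. The metrics $g_j\oplus g_j$ have Einstein constant $-1$ and infinitely many different volumes. The product of two Page metrics is the positive one.
\end{proof}

\end{document}
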